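\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\begin{center}
{\Large\bf Complete negatively curved surfaces\\[3mm] and a conjecture of Milnor}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We disprove Milnor's conjecture on complete umbilic-free surfaces in $\R^3$. There are real analytic entire graphs of negative Gaussian curvature on which the difference of the principal curvatures is arbitrarily close to a positive constant. This difference can be made exactly constant in class $C^2$, but not in class $C^\infty$.
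\end{abstract}

\section{Introduction}

In their 1966 paper on complete surfaces of constant mean curvature, T. Klotz and R. Osserman recorded a conjecture of J. Milnor. We write $k_1\geq k_2$ for the principal curvatures, $H$ for the mean curvature and $K$ for the Gaussian curvature.

\medskip

{\bf Conjecture \cite{KO}:} {\it Let $\Sigma$ be a complete surface immersed in $\R^3$, without umbilic points, on which $k_1^2+k_2^2$ is bounded away from zero. Then either $K$ changes sign or $K\equiv 0$.}

\medskip

The conjecture is also discussed in \cite{KM} and appears in Yau's list \cite{Y}. It would contain Efimov's theorem \cite{E}, according to which no complete $C^2$ surface in $\R^3$ has $K\leq -c<0$. It holds when $H$ is constant \cite{KO}. Smyth and Xavier \cite{SX} proved it when $K\leq 0$ and one of the functions $k_1,k_2$ is bounded away from zero. G\'alvez, Mart\'inez and Teruel \cite{GMT} treated surfaces satisfying these last hypotheses outside a compact set. In higher dimensions, negative Ricci curvature does force the length of the second fundamental form to have infimum zero, both for complete hypersurfaces of $\R^4$ \cite{SX} and for entire graphs of dimension at least three \cite{F}. To our knowledge the conjecture itself has remained open, even for entire graphs.

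Our purpose is to show that it is false. For comparison, we recall the method of \cite{KO}, as developed by Espinar and Rosenberg \cite{ER} for constant mean curvature surfaces in homogeneous spaces. That method works with one function $q$, the squared length of a quadratic differential. In $\R^3$,
$$ q=H^2-K=\tfrac14(k_1-k_2)^2 .$$
The Gauss equation turns the sign of $K$ into a bound for $q$. The Codazzi equation then provides a complete flat metric, and a Liouville theorem makes $q$ constant.

Here we study the same function when $H$ is free. We join the condition $K<0$ to a lower bound for $q$ through the quantities
$$ q_t=-(1-t)K+t\,q ,\qquad 0<t\leq 1 .$$
We show that each $q_t$ can be increased, at all points of a region at once, by a deformation which is small in $C^1$. Section \ref{Sgeom} contains the notation and the statements of this and the other auxiliary results. From them we obtain in Section \ref{Smain} the counterexamples.

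\medskip

{\bf Theorem \ref{main}.} {\it For every $\eps>0$ there is a real analytic function $f:\R^2\to\R$, with $|df|<\eps$, whose graph satisfies $K<0$ and $2<k_1-k_2<2+\eps$. There is also a $C^2$ function, with $|df|<\eps$, whose graph satisfies $K<0$ and $k_1-k_2\equiv 2$.}

\medskip

These graphs are complete, properly embedded and umbilic-free, and $k_1^2+k_2^2\geq 2$ on them. They come from an approximation theorem, proved in Section \ref{Sapprox}, which applies to any orientable negatively curved surface. Section \ref{Sconst} deals with surfaces on which $q$ is constant. There the flat metric argument of \cite{KO,ER} can be recovered for smooth surfaces, with no assumption on $H$.

\medskip

{\bf Theorem \ref{rigid}.} {\it A smooth complete surface in $\R^3$ with $K\leq 0$, on which $q$ is a positive constant, is a right circular cylinder.}

\medskip

So the two halves of Theorem \ref{main} cannot be combined in one smooth example. We do not address the case $K\geq 0$ of the conjecture.

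The Appendix contains the deformation that increases $q_t$. The use of rapid oscillations goes back to Nash \cite{N} and belongs to Gromov's convex integration \cite{G}, and second order correctors like ours are usual in nonlinear geometric optics. The form of the approximation theorem resembles Lohkamp's theorem on scalar curvature \cite{Lo}. We use no result from these works.

\section{The geometry of surfaces with $K\leq 0$}\label{Sgeom}

Throughout, $\Sigma$ is a connected oriented surface without boundary, and smooth means $C^\infty$. An immersion $\psi:\Sigma\to\R^3$ has unit normal $N$, first fundamental form $I$ and shape operator $S$. We use $I$ to identify vectors with covectors, and symmetric endomorphisms with symmetric bilinear forms.

In a conformal parameter $z$, with $I=\lambda|dz|^2$ and Hopf differential $p\,dz^2$, one has $q=4|p|^2/\lambda^2$. If $H$ is constant then $p$ is holomorphic, and away from the zeros of $q$,
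\begin{equation}\label{lap}
\Delta\ln q=4K .
\end{equation}
Suppose moreover that $\Sigma$ is complete, $H\neq0$ and $K\leq 0$. Then $q\geq H^2$, so $\sqrt q\,I$ is a complete flat metric and $\Sigma$ is parabolic. The superharmonic function $\ln q$ is bounded below, hence constant, and $K\equiv0$. This is the argument of \cite{KO} and \cite[Section 4]{ER}.

For a symmetric endomorphism $T$ of a Euclidean plane, put
$$ H(T)=\tfrac12\operatorname{tr}T,\qquad K(T)=\det T,\qquad q(T)=H(T)^2-K(T),$$
$$ q_t(T)=t\,H(T)^2-K(T)=q(T)-(1-t)H(T)^2 .$$
When the argument is omitted, it is $S$.

\begin{lemma}\label{algebra}
Let $0<t\leq1$, and suppose $K\leq0$ and $q>0$ at a point. Put $B=S-(2-t)H\,\mathrm{Id}$. Then for every symmetric $T$,
\begin{equation}\label{expand}
q_t(S+T)=q_t(S)+\langle B,T\rangle+q_t(T).
\end{equation}
The form $B$ is indefinite. If $\xi,\zeta$ are unit vectors spanning its two null lines, and $\varphi$ is the angle between them, then
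\begin{equation}\label{transv}
|B(\xi,\zeta)|\geq t\sqrt q ,
\end{equation}
\begin{equation}\label{rankone}
q_t(a\,\xi\otimes\xi+b\,\zeta\otimes\zeta)=\frac t4(a+b)^2-ab\sin^2\varphi
\qquad (a,b\in\R).
\end{equation}
\end{lemma}

\begin{proof}
Formula \eqref{expand} follows from $q(T)=\frac12|T-H(T)\mathrm{Id}|^2$. The eigenvalues of $B$ are $\beta_\pm=\pm\sqrt q-(1-t)H$. Since $H^2\leq q$,
$$ -\beta_+\beta_-=q-(1-t)^2H^2\geq t\,q>0 .$$
In an orthonormal basis of eigenvectors, the null vectors are, up to sign,
$$ \xi,\ \zeta=(\beta_+-\beta_-)^{-1/2}\bigl(\sqrt{-\beta_-},\,\pm\sqrt{\beta_+}\bigr).$$
Hence $|B(\xi,\zeta)|=-\beta_+\beta_-/\sqrt q$, which gives \eqref{transv}. Finally, the tensor in \eqref{rankone} has trace $a+b$ and determinant $ab\sin^2\varphi$.
\end{proof}

We measure deformations with respect to a fixed smooth immersion $\psi_0$, whose invariants are denoted by $I_0,K_0,q_0$. For $F:\Sigma\to\R^3$ we consider the function
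$$ \|F\|_1=|F|+|dF| $$
on $\Sigma$, where $|dF|$ is the operator norm for $I_0$. The Hessian $\nabla^2F$ is also taken for $I_0$. If $\|\psi-\psi_0\|_1<1/2$, then $\psi$ is an immersion and $\frac14I_0\leq I\leq\frac94I_0$. In particular $\psi$ is complete if $\psi_0$ is.

The next lemma is proved in the Appendix. A prime marks the invariants of $\psi'$.

\begin{lemma}\label{push}
For each $M\geq1$ there are constants $C\geq1$ and $\alpha_0\in(0,1]$, depending only on $M$, with the following property. Let $\psi$ be a smooth immersion with $\|\psi-\psi_0\|_1<1/2$. Let $t:\Sigma\to(0,1]$ and $\alpha:\Sigma\to[0,\alpha_0]$ be smooth, with $\supp\alpha$ compact, and assume
$$ K\leq0,\qquad M^{-1}\leq q\leq M,\qquad t\geq M^{-1}\qquad\text{on }\supp\alpha .$$
Then for every $\eta>0$ there is a smooth immersion $\psi'$, equal to $\psi$ outside $\supp\alpha$, such that
\begin{gather}
\|\psi'-\psi\|_1\leq\eta,\label{p1}\\
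|\nabla^2(\psi'-\psi)|+|K'-K|+|q'-q|\leq C\alpha+\eta,\label{p2}\\
C^{-1}\alpha^2-\eta\ \leq\ q'_t-q_t\ \leq\ C\alpha^2+\eta .\label{p3}
\end{gather}
\end{lemma}

The constants do not depend on the derivatives of $S$, $t$ or $\alpha$. This is what allows us to iterate the lemma, and it leads to the following two results. Their proofs are deferred to Sections \ref{Sapprox} and \ref{Sconst}.

\begin{theorem}\label{approx}
Let $\psi_0:\Sigma\to\R^3$ be a smooth immersion with $K_0<0$. Let $\mu,q_-,q_+,\eps$ be continuous functions on $\Sigma$ such that
$$ 0\leq\mu<-K_0,\qquad 0<q_-<q_+,\qquad q_0<q_+,\qquad \eps>0 .$$
Then there is a smooth immersion $\psi$ with
$$ \|\psi-\psi_0\|_1<\eps,\qquad K<-\mu,\qquad q_-<q<q_+ .$$
\end{theorem}

\begin{theorem}\label{exact}
Let $\psi_0:\Sigma\to\R^3$ be a smooth immersion with $K_0<0$ and $q_0<1$, and let $\eps$ be a positive continuous function. Then there is a $C^2$ immersion $\psi$ with $\|\psi-\psi_0\|_1<\eps$, $K<0$ and $q\equiv1$.
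\end{theorem}

\section{Complete surfaces with $K<0$}\label{Smain}

\begin{theorem}\label{main}
For every $\eps>0$ there is a real analytic function $f:\R^2\to\R$, with $|df|<\eps$, whose graph satisfies $K<0$ and $2<k_1-k_2<2+\eps$. There is also a $C^2$ function, with $|df|<\eps$, whose graph satisfies $K<0$ and $k_1-k_2\equiv 2$.
\end{theorem}

\begin{proof}
We deform an almost horizontal saddle, and check that the result is still a graph.

Fix $0<\delta<\min\{1/4,\eps/8\}$ and put
$$ f_0(x,y)=\delta\bigl(\sqrt{1+x^2}-\sqrt{1+y^2}\bigr),\qquad \psi_0=(x,y,f_0).$$
The Euclidean Hessian of $f_0$ is diagonal, with entries $\delta(1+x^2)^{-3/2}$ and $-\delta(1+y^2)^{-3/2}$. So $K_0<0$ and $q_0\leq\delta^2<1$. Also $|df_0|\leq\sqrt2\,\delta$.

Let $\psi=(P,\psi_3):\R^2\to\R^2\times\R$ be a $C^2$ map with $\|\psi-\psi_0\|_1<\delta$. In Euclidean norms,
$$ |dP-\mathrm{Id}|\leq2\delta\leq\tfrac12,\qquad |d\psi_3|\leq4\delta .$$
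Thus $P$ is a diffeomorphism of $\R^2$ and $|dP^{-1}|\leq2$. The image of $\psi$ is the graph of $f=\psi_3\circ P^{-1}$, which is as regular as $\psi$ and satisfies $|df|\leq8\delta<\eps$.

Apply Theorem \ref{approx} with $\mu=0$, $q_-=1$, $q_+=(1+\eps/2)^2$ and tolerance $\delta$. We get a smooth $f$ satisfying the inequalities of the first assertion. These are strict inequalities on the $2$-jet of $f$. By Whitney's theorem \cite{W}, for any positive continuous function $\eta$ on $\R^2$ there is a real analytic function whose derivatives of order at most two differ from those of $f$ by less than $\eta$. For $\eta$ small enough, this function satisfies the same inequalities.

The second assertion follows by using Theorem \ref{exact} instead.
\end{proof}

\begin{remark}
Taking $q_-$ unbounded, we obtain analytic entire graphs with $K<0$ on which $k_1-k_2$ tends to infinity as fast as we wish. Theorem \ref{approx} also shows that every smooth complete orientable surface with $K<0$ can be $C^1$-approximated by counterexamples to the conjecture.
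\end{remark}

\begin{remark}
The graphs of Theorem \ref{main} are bi-Lipschitz to the plane, hence parabolic, and $\ln q$ is bounded on them. Of the argument recalled in Section \ref{Sgeom}, what fails is therefore \eqref{lap}. By \cite{E} these graphs have $\sup K=0$, and by \cite{SX} the mean curvature of the smooth ones takes both signs.
\end{remark}

\section{Surfaces with $q$ almost prescribed}\label{Sapprox}

We prove Theorem \ref{approx}. We may assume $\eps\leq1/2$. Put
$$ \sigma=\tfrac12(q_+-q_-),\qquad r_t=q_-+(1-t)\sigma ,$$
and, for an immersion $\psi$,
$$ D=-K-\mu,\qquad \Phi_t=(1-t)D+t\,(q-r_t).$$
Directly from the definitions,
\begin{gather}
\Phi_t=q_t-(1-t)\mu-t\,r_t=D+t\,(H^2+\mu-r_t),\label{Phi}\\
\Phi_{\hat t}-\Phi_t=(\hat t-t)\,(H^2+\mu-r_t+\hat t\sigma).\label{dPhi}
\end{gather}
The first equality shows that a deformation of $\psi$ changes $\Phi_t$ and $q_t$ by the same amount.

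\begin{definition}
Let $t:\Sigma\to(0,1]$ be smooth. A smooth immersion $\psi$ is $t$-admissible if, at every point,
$$ \|\psi-\psi_0\|_1<\eps,\qquad D>0,\qquad q<q_+,\qquad \Phi_t>0 .$$
\end{definition}

Since $\Phi_1=q-q_-$, we must find a $1$-admissible immersion. When $\mu=0$, the condition $\Phi_t>0$ says that $(H,-K)$ lies above a parabolic arch. As $t$ increases the arch rises, while its feet on the axis $K=0$ move slightly inwards. Hence no deformation is needed near the feet, where it could destroy the sign of $K$. The following lemma makes this precise.

\begin{lemma}\label{feet}
Let $0<t\leq\hat t\leq1$. Suppose that at some point $D>0$, $\Phi_t>0$, and either $D\leq t^2\sigma$ or $q\geq q_+-\sigma$. Then $\Phi_{\hat t}>0$ at that point.
\end{lemma}

\begin{proof}
In the first case \eqref{Phi} gives $H^2+\mu-r_t>-D/t\geq-t\sigma$, so $\Phi_{\hat t}\geq\Phi_t$ by \eqref{dPhi}. In the second case $q\geq q_-+\sigma>r_{\hat t}$, and the conclusion follows from the definition of $\Phi_{\hat t}$.
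\end{proof}

Next we show that $t$ can be increased by an amount that does not depend on the immersion.

\begin{lemma}\label{step}
Let $E\subset W\subset\Sigma$, with $E$ compact and $W$ open and relatively compact, and let $0<t_*\leq1$. There is $\delta>0$ with the following property. Let $t,\hat t:\Sigma\to(0,1]$ be smooth functions such that
$$ t\leq\hat t\leq t+\delta,\qquad t\geq t_*\ \text{ on }W,\qquad \hat t=t\ \text{ outside }E .$$
Then for every $t$-admissible $\psi$ there is a $\hat t$-admissible $\psi'$ equal to $\psi$ outside $W$.
\end{lemma}

\begin{proof}
We fix the constants first. Put
$$ s=t_*^2\min_{\overline W}\sigma,\qquad M=\max\Bigl\{\frac1{t_*},\ \frac4s,\ \max_{\overline W}q_+\Bigr\}.$$
Let $C,\alpha_0$ be given by Lemma \ref{push}, and put
$$ \alpha_1=\min\Bigl\{\alpha_0,\frac{s}{8C}\Bigr\},\qquad \delta=\frac{\alpha_1^2}{2CM}.$$

Given $t$, $\hat t$ and $\psi$, consider the sets
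\begin{align*}
Z&=\{x\in E:\ D\geq s/2,\ \ q\leq q_+-s/2\},\\
V&=\{x\in W:\ D>s/4,\ \ q<q_+-s/4\}.
\end{align*}
Then $Z$ is compact and $V$ is an open neighborhood of it. Choose a smooth $\alpha:\Sigma\to[0,\alpha_1]$, with compact support in $V$, equal to $\alpha_1$ on $Z$. On $V$ we have $K<0$ and $s/4<D\leq q\leq M$, so Lemma \ref{push} applies. Take $\eta$ smaller than $s/8$, than $\alpha_1^2/(2C)$, and than the minima over $\supp\alpha$ of the positive functions $\Phi_t$ and $\eps-\|\psi-\psi_0\|_1$. Let $\psi'$ be the resulting immersion.

By \eqref{p2},
\begin{equation}\label{move}
|D'-D|<s/4,\qquad |q'-q|<s/4 .
\end{equation}
Since the deformation is supported in $V$, we still have $D'>0$ and $q'<q_+$. By \eqref{p1} and \eqref{p3}, also $\|\psi'-\psi_0\|_1<\eps$ and $\Phi'_t>0$. So $\psi'$ is $t$-admissible, and it remains to check that $\Phi'_{\hat t}>0$. There are three cases.

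\begin{itemize}
\item Outside $E$, we have $\hat t=t$.

\item On $E\setminus Z$, \eqref{move} gives either $D'<s\leq t^2\sigma$ or $q'>q_+-s\geq q_+-\sigma$. Lemma \ref{feet} applies to $\psi'$.

\item On $Z$, \eqref{p3} gives $\Phi'_t>\alpha_1^2/(2C)$. Since $r_t\leq q_+\leq M$, \eqref{dPhi} gives
$$ \Phi'_{\hat t}\geq\Phi'_t-\delta M>0 .$$
\end{itemize}
This proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{approx}]
By \eqref{Phi}, $\Phi_t\geq D-t\,q_+$. So $\psi_0$ is $t_0$-admissible for any smooth $t_0:\Sigma\to(0,1]$ with $t_0<(-K_0-\mu)/q_+$. Fix such a function.

Let $\{\beta_j\}_{j\geq1}$ be a smooth partition of unity with compact supports $E_j$, and let $W_j\supset E_j$ be relatively compact open sets forming a locally finite family. Put
$$ t_j=t_0+(1-t_0)(\beta_1+\dots+\beta_j).$$
Let $\delta_j$ be given by Lemma \ref{step} for $E_j$, $W_j$ and $t_*=\min_{\overline{W_j}}t_0$. Divide the segment from $t_{j-1}$ to $t_j$ into finitely many steps of size at most $\delta_j$. Applying the lemma at each step, we turn a $t_{j-1}$-admissible immersion into a $t_j$-admissible one, without changing it outside $W_j$.

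Do this for $j=1,2,\dots$ in turn. Each point has a neighborhood on which, from some index on, the immersion no longer changes and $t_j=1$. The limit is therefore smooth and $1$-admissible.
\end{proof}

\section{Surfaces with $q$ constant}\label{Sconst}

We first construct such surfaces in class $C^2$, by an iteration of Nash's type.

\begin{proof}[Proof of Theorem \ref{exact}]
Assume $\eps\leq1/2$ and put $\mu=-K_0/2$. Let $C,\alpha_0$ be the constants of Lemma \ref{push} for $M=4$, and set
$$ \gamma=\min\Bigl\{\alpha_0,\frac1{2\sqrt C}\Bigr\},\qquad
\vartheta=1-\frac{\gamma^2}{2C},\qquad L=\frac{3C\gamma}{1-\sqrt\vartheta}.$$
Choose a continuous function $0<\tau\leq1/2$ with $L\sqrt\tau<\mu/2$. By Theorem \ref{approx} there is a smooth immersion $\psi_1$ with
$$ \|\psi_1-\psi_0\|_1<\eps/2,\qquad K<-\mu,\qquad 1-\tau<q<1 .$$

We construct smooth immersions $\psi_n$, $n\geq1$. Denote by $K_n$ the curvature of $\psi_n$ and by $w_n$ its function $1-q$. We require
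\begin{gather}
\|\psi_{n+1}-\psi_n\|_1\leq2^{-n-1}\eps,\qquad 0<w_{n+1}\leq\vartheta\,w_n,\label{it1}\\
|\nabla^2(\psi_{n+1}-\psi_n)|+|K_{n+1}-K_n|\leq3C\gamma\sqrt{w_n}.\label{it2}
\end{gather}
Then $w_n\leq\vartheta^{n-1}\tau$, and the right-hand sides of \eqref{it2} add up to at most $L\sqrt\tau<\mu/2$.

Fix smooth functions $\chi_j\geq0$ with compact, locally finite supports, such that $\sum\chi_j^2=1$ and at most two of them are nonzero at each point. One can take suitable functions of a smooth exhaustion function. Note that $\sum\chi_j\leq2$.

Given $\psi_n$, apply Lemma \ref{push} successively for $j=1,2,\dots$, with
$$ t\equiv1,\qquad \alpha=\gamma\chi_j\sqrt{w_n},\qquad
\eta=2^{-j}\min_{\supp\chi_j}\min\Bigl\{\frac{\gamma^2w_n}{2C},\ C\gamma\sqrt{w_n},\ \frac{\eps}{2^{n+1}}\Bigr\}.$$
After any number of these steps, the accumulated change of $q$ lies between $-w_n/8$ and $w_n/2$, and that of $K$ is at most $3C\gamma\sqrt{w_n}$ in absolute value. So the inequalities $1/4\leq q<1$, $K<-\mu/2$ and $\|\psi-\psi_0\|_1<\eps$ persist, and the lemma can be applied again. The process is locally finite, and defines a smooth $\psi_{n+1}$. Adding up \eqref{p3}, the total increase of $q$ lies between $\gamma^2w_n/(2C)$ and $w_n/2$. Together with \eqref{p1} and \eqref{p2}, this gives \eqref{it1} and \eqref{it2}.

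The sequence $\psi_n$ converges in $C^2$ on compact sets. Its limit satisfies $\|\psi-\psi_0\|_1<\eps$, $K\leq-\mu/2$ and $q\equiv1$.
\end{proof}

For smooth surfaces, the Codazzi equation again produces a flat metric.

\begin{theorem}\label{rigid}
A smooth complete surface in $\R^3$ with $K\leq 0$, on which $q$ is a positive constant, is a right circular cylinder.
\end{theorem}

\begin{proof}
We first find the flat metric, then bound the gradient of $H$, and finally integrate the Gauss equation.

Rescale so that $q=1$, and pass to the universal cover. Then $k_1=H+1$, $k_2=H-1$, $K=H^2-1$ and $|H|\leq1$. Let $e_1,e_2$ be a global orthonormal principal frame, write $H_i=e_iH$, and let $\omega$ be the connection form, so that the covariant derivative of $e_1$ is $\omega\otimes e_2$. The Codazzi equations give $\omega(e_1)=H_2/2$ and $\omega(e_2)=H_1/2$. Using also $K=-d\omega(e_1,e_2)$, we obtain
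\begin{gather}
[e_1,e_2]=-\tfrac12H_2\,e_1-\tfrac12H_1\,e_2,\label{bracket}\\
-2K=e_1H_1-e_2H_2+\tfrac12(H_1^2+H_2^2).\label{gauss}
\end{gather}

By \eqref{bracket}, the fields $e^{-H/2}e_1$ and $e^{H/2}e_2$ commute. They are bounded, hence complete. So they are the coordinate fields of a diffeomorphism $(u,v):\Sigma\to\R^2$, and
$$ I=e^{-H}du^2+e^{H}dv^2 .$$
This metric is bi-Lipschitz to the complete flat metric $du^2+dv^2$. In these coordinates \eqref{gauss} becomes
\begin{equation}\label{flat}
2(1-H^2)=(e^{H})_{uu}+(e^{-H})_{vv}.
\end{equation}

Next we use a Riccati equation along characteristics, in the manner of Lax \cite{La}. Put $h_\pm=H_1\pm H_2$. From \eqref{bracket} and \eqref{gauss},
$$ (e_1\mp e_2)\,h_\pm=-2K-\tfrac12h_\pm^2\leq2-\tfrac12h_\pm^2 .$$
The fields $e_1\mp e_2$ are complete. A value $h_\pm<-2$ would force a blow-up in finite positive time, and a value $h_\pm>2$ in finite negative time. So $|h_\pm|\leq2$, and $H$ is Lipschitz.

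Let $\chi\geq0$ be smooth, compactly supported and equal to $1$ on the unit disk, and put $\chi^R(u,v)=\chi(u/R,v/R)$. For any constant $c\in[-1,1]$, \eqref{flat} gives
\begin{equation}\label{test}
2\int(1-H^2)\chi^R=\int(e^H-e^c)\,\chi^R_{uu}+\int(e^{-H}-e^{-c})\,\chi^R_{vv}.
\end{equation}
The right-hand side is bounded independently of $R$, so $1-H^2$ is integrable. Being Lipschitz, it tends to zero at infinity. The exterior of a disk is connected, so $H$ tends to a limit $c=\pm1$. Outside a compact set $|H-c|\leq1-H^2$, and thus $H-c$ is integrable. With this choice of $c$, the right-hand side of \eqref{test} is $O(R^{-2})$. Hence $H\equiv c$. The principal curvatures are then constant and exactly one of them vanishes, so the surface is a right circular cylinder.
\end{proof}

\section{Appendix}

We prove Lemma \ref{push}. By Lemma \ref{algebra}, a wave whose phase has differential in a null direction of $B$ changes $q_t$ only to second order, and by a nonnegative amount. Even with both null directions, this gain vanishes at the common zeros of the two waves. We add a smaller corrector which spreads the gain over all points. It is based on the identity
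\begin{equation}\label{key}
a^2+b^2+\bigl(a^2-\tfrac12\bigr)\bigl(b^2-\tfrac12\bigr)=\bigl(a^2+\tfrac12\bigr)\bigl(b^2+\tfrac12\bigr)\geq\tfrac14 .
\end{equation}

\begin{proof}[Proof of Lemma \ref{push}]
The construction depends on a small number $\rho$, chosen first, and on a large frequency $\Lambda$. The constants implicit in $O(\cdot)$ depend only on $M$. The symbol $o(1)$ denotes terms that tend uniformly to zero as $\Lambda\to\infty$, all other data being fixed. Norms for $I$ and for $I_0$ are comparable by absolute constants. We shall use repeatedly that, for $c$ smooth with compact support and $\theta$ smooth near $\supp c$,
\begin{equation}\label{wave}
\nabla^2\bigl(-\Lambda^{-2}c\cos\Lambda\theta\bigr)=c\,\cos(\Lambda\theta)\,d\theta\otimes d\theta+o(1).
\end{equation}

\medskip

{\bf Step 1: the phases.} Put $E=\supp\alpha$. By Lemma \ref{algebra}, $B$ is indefinite on a neighborhood of $E$, and on $E$ we have
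\begin{equation}\label{Bbounds}
|B|=O(1),\qquad |B(\xi,\zeta)|\geq M^{-3/2}.
\end{equation}
The two null lines form two smooth line fields. Indeed, they can be labelled by requiring that the positive rotation from the first to the second sweep out the lines on which $B>0$. We write $\xi$ and $\zeta$ for unit vectors in them. These are defined only up to sign, but $\xi\otimes\xi$, $\zeta\otimes\zeta$ and $\sin^2\varphi$ are well defined and smooth.

Each point of $E$ has a neighborhood carrying smooth functions $u,v$ with $|du-\xi|<\rho$ and $|dv-\zeta|<\rho$, for a local choice of signs. Cover $E$ by finitely many open sets $U_j$ carrying such functions $u_j,v_j$. We can do this so that each $U_j$ has a label $n_j\in\{1,2,3\}$ and distinct sets with the same label are disjoint. To see this, take a fine triangulation and the open stars of the vertices of its barycentric subdivision, and label the star of the barycenter of a $k$-simplex by $k+1$. Choose $\chi_j\in C^\infty_c(U_j)$ with $\sum\chi_j^2=1$ on $E$.

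\medskip

{\bf Step 2: the two waves.} Put
$$ a=\sum_j\chi_j\cos(\Lambda n_ju_j),\qquad b=\sum_j\chi_j\cos(\Lambda n_jv_j).$$
At most three terms of each sum are nonzero at any point, so $a^2,b^2\leq3$ on $E$. Define
$$ \phi_1=-\frac{\alpha}{\Lambda^2}\sum_j\frac{\chi_j}{n_j^2}\bigl(\cos(\Lambda n_ju_j)+\cos(\Lambda n_jv_j)\bigr).$$
By \eqref{wave},
\begin{equation}\label{first}
\nabla^2\phi_1=\alpha\,T_1+O(\rho)+o(1),\qquad T_1=a\,\xi\otimes\xi+b\,\zeta\otimes\zeta ,
\end{equation}
and $\langle B,T_1\rangle=0$. Now set
$$ G=\Bigl(\sin^2\varphi-\frac t2\Bigr)ab+\frac t4\Bigl(a^2-\frac12\Bigr)\Bigl(b^2-\frac12\Bigr).$$
By \eqref{rankone} and \eqref{key}, on $E$,
\begin{equation}\label{gain}
q_t(T_1)+G=\frac t4\Bigl(a^2+\frac12\Bigr)\Bigl(b^2+\frac12\Bigr)\in\Bigl[\frac1{16M},\,4\Bigr].
\end{equation}

\medskip

{\bf Step 3: the corrector.} We look for $\phi_2$ with $\langle B,\nabla^2\phi_2\rangle=\alpha^2G+o(1)$. On $E$,
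\begin{align*}
a^2-\frac12={}&\frac12\sum_j\chi_j^2\cos(2\Lambda n_ju_j)\\
&+\sum_{j<k}\chi_j\chi_k\bigl(\cos\Lambda(n_ju_j+n_ku_k)+\cos\Lambda(n_ju_j-n_ku_k)\bigr).
\end{align*}
If $j\neq k$ and $U_j$ meets $U_k$, then $n_j\neq n_k$. So, whatever the local signs, each phase appearing in $a$ or in $a^2-\frac12$ has differential $m\xi+O(\rho)$, where $m$ is an integer with $1\leq|m|\leq6$. The same holds for $b$ and $b^2-\frac12$, with $\zeta$ in place of $\xi$. Expanding the products of cosines, we can write on $E$
$$ G=\sum_l c_l\cos\Lambda\theta_l .$$
This is a finite sum. The functions $c_l$ and $\theta_l$ are smooth and independent of $\Lambda$, each $c_l$ has compact support in the domain of $\theta_l$, and $\sum_l|c_l|=O(1)$ on $E$. Moreover, at each point of $E\cap\supp c_l$,
$$ d\theta_l=m\,\xi+m'\zeta+O(\rho),\qquad 1\leq|m|,|m'|\leq6 .$$
Since $\xi$ and $\zeta$ are null, $B(d\theta_l,d\theta_l)=2mm'B(\xi,\zeta)+O(\rho)$. By \eqref{Bbounds}, for $\rho$ small,
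$$ |B(d\theta_l,d\theta_l)|\geq M^{-3/2}\qquad\text{on }E\cap\supp c_l .$$
Therefore
$$ \phi_2=-\frac{\alpha^2}{\Lambda^2}\sum_l\frac{c_l\cos\Lambda\theta_l}{B(d\theta_l,d\theta_l)} $$
is a smooth function supported in $E$. By \eqref{wave},
\begin{equation}\label{second}
\nabla^2\phi_2=O(\alpha^2)+o(1),\qquad \langle B,\nabla^2\phi_2\rangle=\alpha^2G+o(1).
\end{equation}

\medskip

{\bf Step 4: the new immersion.} Put $\phi=\phi_1+\phi_2$, $T=\nabla^2\phi$ and
$$ \psi'=\psi+\phi N .$$
We have $|\phi|+|d\phi|=o(1)$ and $T=O(\alpha)+O(\rho)+o(1)$. Hence
$$ \|\psi'-\psi\|_1=o(1),\qquad \nabla^2(\psi'-\psi)=T\,N+o(1).$$
For $\Lambda$ large, $\psi'$ is thus an immersion, with $I'=I+o(1)$ and $N'=N+o(1)$. Its second fundamental form is $\langle\nabla^2\psi',N'\rangle$, so
$$ S'=S+T+o(1).$$
Since $|S|=O(1)$ on $E$, the left-hand side of \eqref{p2} is $O(\alpha)+O(\rho)+o(1)$. Finally, by \eqref{expand}, \eqref{first} and \eqref{second},
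\begin{align*}
q'_t-q_t&=\langle B,T\rangle+q_t(T)+o(1)\\
&=\alpha^2\bigl(G+q_t(T_1)\bigr)+O(\alpha^3)+O(\rho)+o(1).
\end{align*}
Choose $\alpha_0$, depending only on $M$, so that the term $O(\alpha^3)$ is at most $\alpha^2/(32M)$ in absolute value. By \eqref{gain}, the first two terms then add up to a number between $\alpha^2/(32M)$ and $5\alpha^2$. Taking $\rho$ small and then $\Lambda$ large, we obtain \eqref{p1}, \eqref{p2} and \eqref{p3}, with $C$ depending only on $M$.
\end{proof}

\end{document}
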